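# Flat strips and Wilking's conjecture on dual leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilking conjectured that the dual leaves of a singular Riemannian foliation of a complete nonnegatively curved manifold are complete. We prove this for all compact manifolds, and for noncompact manifolds that have bounded curvature or a bounded leaf. We also prove the Berestovskii–Guijarro smoothness conjecture for Riemannian submersions of open nonnegatively curved manifolds that have bounded curvature or a compact fibre. Both results follow from a flat strip theorem that holds in the presence of singular and non-closed leaves.

## 1. Introduction

Throughout, $M$ is a connected, complete, smooth Riemannian manifold of dimension $m\ge2$ with $\sec\ge0$.

A *singular Riemannian foliation* $\mathcal F$ is a partition of $M$ into connected, complete, injectively immersed submanifolds, called leaves, with two properties. Every vector tangent to a leaf extends to a smooth vector field tangent to all leaves. A geodesic normal to one leaf is normal to every leaf it meets. Vectors tangent to the leaves are *vertical*, and vectors normal to them are *horizontal*. The *dual leaf* through $p$ is the set of points joined to $p$ by broken horizontal geodesics. Piecewise smooth horizontal curves give the same set.

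**Conjecture** (Wilking [W]). *The dual leaves are intrinsically complete.*

A related conjecture of Berestovskii and Guijarro [BG] concerns submetries $P:M\to Y$ onto smooth Riemannian manifolds. They showed that such a map is a $C^{1,1}$ Riemannian submersion, and conjectured that it is $C^\infty$ when $\sec_M\ge0$.

### Previous results

Wilking [W] showed that in positive curvature there is only one dual leaf. In nonnegative curvature he showed that complete dual leaves form a singular Riemannian foliation. He proved completeness in three cases:

- orbits of isometric group actions;
- foliations of compact manifolds *without singular leaves*;
- the fibres of the Sharafutdinov retraction.

Silva and Sperança [SS] proved the conjecture for symmetric spaces. To my knowledge it has remained open for general compact $M$.

Lytchak and Wilking [LW] proved the Berestovskii–Guijarro conjecture when $M$ is compact, positively curved or symmetric. For general $M$ they proved that the fibres are $C^2$, and reduced smoothness to completeness of the dual leaves.

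### New results

Write $B_R(S)$ for the $R$-neighbourhood of a set $S$. We work under the following hypothesis.

> $(*)$ For some leaf $L_0$, every dual leaf $N$ and every $R>0$, the injectivity radius of $M$ is bounded away from zero on $B_R(L_0)\cap B_R(N)$.

It holds in each of these cases:

1. $M$ is compact.
2. $M$ has positive injectivity radius. By Sharafutdinov [Sh], this includes every $M$ with $0\le\sec\le\mathrm{const}$.
3. One leaf is bounded.
4. All dual leaves are bounded, as for the Sharafutdinov retraction.
5. The leaves are orbits of an isometric action.

Thus $(*)$ contains Wilking's three cases and the symmetric case.

**Theorem A.** *Let $\mathcal F$ be a singular Riemannian foliation satisfying $(*)$. Then its dual leaves are complete and form a singular Riemannian foliation. In particular, Wilking's conjecture holds for every compact manifold.*

**Corollary B.** *Assume $(*)$ and $\mathcal F\ne\{M\}$. If all sectional curvatures are positive at one point of $M$, then any two points of $M$ are joined by a broken horizontal geodesic.*

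**Theorem C.** *Let $P:M\to Y$ be a submetry onto a smooth Riemannian manifold. Suppose that $M$ has positive injectivity radius (for example, bounded curvature), or that $P$ has a compact fibre. Then $P$ is $C^\infty$.*

I do not know how to remove $(*)$, so the two conjectures are not settled here for all noncompact manifolds. A counterexample to either would need unbounded curvature, no bounded leaf, and an unbounded dual leaf.

### Method

We follow the central idea of Cao and Shaw [CS, Theorem 4]: combine a Cheeger–Gromoll convex exhaustion with the flat strips generated by vectors that *stay vertical under horizontal parallel transport*. For the Sharafutdinov retraction, this criterion for flat strips is due to Guijarro [G], building on Perelman [P]. We do not use [CS, Proposition 6], whose proof is questioned in [W].

Let $\mathcal O(v)$ be the set of parallel translates of $v\in TM$ along broken horizontal geodesics. Call $v$ *permanently vertical* if every vector in $\mathcal O(v)$ is vertical. This is condition (4.2) of [CS]. Write $\gamma_v(t)=\exp(tv)$ and $\Phi_tv=\dot\gamma_v(t)$.

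**Theorem D** (flat strips). *Assume $(*)$, and let $v$ be a permanently vertical unit vector.*

*(a) Let $c$ be a horizontal unit speed geodesic, and let $V$ be parallel along $c$ with $V(0)=v$. Then $F(s,t)=\exp(tV(s))$ is a totally geodesic isometric immersion of $\mathbb R^2$. Its $t$-lines are vertical and its $s$-lines are horizontal.*

*(b) $\Phi_t(\mathcal O(v))=\mathcal O(\Phi_tv)$ for all $t\in\mathbb R$.*

Perelman's maximum argument needs horizontal segments of a fixed length to minimize the distance between nearby leaves. This fails near singular leaves. We replace the maximum argument by an iteration and a degree argument (§5). The iteration uses a lemma that lifts whole families of curves, continuously and almost horizontally, across the singular leaves (§3). The convex exhaustion (§4) confines the iteration to a region where $(*)$ applies.

## 2. Preliminaries

We prove Theorem D and the completeness of dual leaves in two settings at once.

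**(S)** $\mathcal F$ is a singular Riemannian foliation.

**(R)** The leaves are the components of the fibres of a $C^2$ Riemannian submersion onto a smooth Riemannian manifold.

In both settings the leaves are $C^2$ and geodesics that start horizontally stay horizontal. Every vertical vector extends to a compactly supported $C^1$ vertical field. We write $L_x$ for the leaf through $x$ and $H_x$ for the horizontal space.

### Local equidistance

Let $Q$ be a small piece of $L_x$ around $x$, and put $\varrho=d(\cdot,Q)$. On a small neighbourhood $U$ of $x$, the function $\varrho^2$ is $C^1$, vanishes only on $Q$, and has horizontal gradient. Hence:

> **(E)** The function $\varrho$ is constant along every $C^1$ curve in $U$ with vertical velocity. For each leaf $L$, the set $\varrho(L\cap U)$ is countable.

The second assertion holds because $L\cap U$ has countably many components in the topology of $L$. By (E), a curve with vertical velocity stays in one leaf.

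### A tensor detecting horizontal vectors

As $E$ ranges over the compactly supported $C^1$ vertical fields, the open sets $\{X\in TM:\langle X,E\rangle\ne0\}$ cover the non-horizontal vectors. Choose a countable subcover, given by $E_1,E_2,\dots$. For positive numbers $a_i$ decreasing fast enough,
$$AX=\sum_i a_i\langle X,E_i\rangle E_i$$
defines a $C^1$ field of symmetric nonnegative endomorphisms. Its image is vertical, and $\ker A_x=H_x$ at every point.

### Dual leaves

Dual leaves are orbits of a family of vector fields. In case (S) this is [W, Proposition 2.1 and Remark 2.2(b)]. In case (R), take the horizontal lifts of those local smooth fields on the base whose integral curves are geodesics. These lifts are $C^1$.

The orbit theorem [St] gives the following, with $k=\infty$ in case (S) and $k=1$ in case (R).

- A dual leaf $N$ is a connected, injectively immersed $C^k$ submanifold, and $H_x\subset T_xN$.
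- Its tangent spaces are spanned by the push-forwards of the generating fields under compositions of their flows.
- For $1\le l\le k$, a $C^l$ map into $M$ with image in $N$ is $C^l$ as a map into $N$.

These facts and the next lemma use neither curvature nor completeness of the ambient manifold.

**Lemma 1.** *A Lipschitz curve whose velocity is horizontal almost everywhere stays in one dual leaf.*

*Proof.* The claim is local. Let $x$ lie on the curve, and let $N$ be its dual leaf. The normal space $\nu_xN$ is vertical, so there are vertical fields $E_1,\dots,E_l$ whose values at $x$ form a basis of it. Let $\phi_a$ be the composition of their flows for times $a=(a_1,\dots,a_l)$.

The map $(y,a)\mapsto\phi_a(y)$ is a $C^1$ diffeomorphism from a neighbourhood of $(x,0)$ in $N\times\mathbb R^l$ onto a neighbourhood of $x$. Regard $a$ as a function there.

Let $X$ be horizontal at $\phi_a(y)$, and put $D=d_y\phi_a$. Since $D$ preserves vertical spaces, $D^*X\in H_y\subset T_yN$. Therefore $da(DD^*X)=0$. Since $\|DD^*-I\|\le C|a|$, we obtain
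$$|da(X)|\le C'|a|\,|X|.$$
By Gronwall's inequality, $a$ vanishes along the curve near the given time. ∎

Give $TM$ the Sasaki metric. The preimages of the leaves under the foot point map $\operatorname{pr}:TM\to M$ form a foliation of the same type, (S) or (R). Its horizontal curves are the parallel fields along horizontal curves of $M$.

Let $\Omega\subset M$ be an open union of leaves. Write $\mathcal O_\Omega(v)$ for the set of parallel translates of $v$ along broken horizontal geodesics in $\Omega$. This is a dual leaf in $T\Omega$. By Lemma 1, it is invariant under parallel transport along Lipschitz horizontal curves in $\Omega$.

The next lemma is Wilking's [W, §3]. We include its proof to cover case (R).

**Lemma 2.** *If $v$ is normal to a dual leaf $N$, then $\mathcal O(v)\subset\nu N$. In particular, $v$ is permanently vertical.*

*Proof.* Let $c:\mathbb R\to N$ be a horizontal unit speed geodesic, and let $L=L_{c(0)}$. Let $\Lambda$ be the $(m-1)$-dimensional space of variation fields of $c$ through unit speed geodesics starting normally to $L$.

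By [W, Corollary 10], $\Lambda=\Upsilon\oplus\Pi$. Here $\Upsilon$ is spanned by the fields that vanish somewhere, and $\Pi$ consists of the parallel fields in $\Lambda$. The two summands are pointwise orthogonal.

Put $\Lambda_N=\{J\in\Lambda:J(0)\in TN\}$. Since $L$ and $N$ are transverse, $\dim\Lambda_N=\dim N-1$. Elements of $\Lambda_N$ come from horizontal geodesics starting on $L\cap N$, so they are everywhere tangent to $N$.

Suppose $J\in\Lambda$ comes from a variation $c_a$ and $J(s_0)=0$. Differentiating $A\dot c_a(s_0)=0$ gives $AJ'(s_0)=0$. So $J$ also comes from a variation by horizontal geodesics through $c(s_0)$. Hence $\Upsilon\subset\Lambda_N$.

The orthogonal complement of $\Pi\cap\Lambda_N$ in $\Pi$ therefore has dimension $\operatorname{codim}N$, and its elements are pointwise orthogonal to $\dot c$ and $\Lambda_N$. Outside a discrete set of times, $\dot c$ and $\Lambda_N$ span $TN$. Thus $\nu N$ is spanned by parallel fields along $c$. ∎

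### Berger's comparison

Call a unit vector $w$ *$r$-good* if the following holds. Every Jacobi field $J$ along $\gamma_w$ with $J'(0)=0$ satisfies $|J(t)|\le|J(0)|$ for $0\le t\le r$, with equality only if $J$ is parallel on $[0,t]$.

**Lemma 3.** *If the injectivity radius is at least $\iota$ on $B_\iota(x)$, then every unit vector at $x$ is $r$-good for $r=\iota/(40m)$.*

*Proof.* The geodesic $\gamma_w$ minimizes on $[-\iota/2,\iota/2]$. Let $\mathcal R\ge0$ be its Jacobi operator. Applying the index inequality to parallel fields multiplied by $\cos(\pi t/\iota)$ gives
$$\int_0^{\iota/4}\|\mathcal R\|\le\int_0^{\iota/4}\operatorname{tr}\mathcal R\le\frac{(m-1)\pi^2}{\iota}.$$
In a parallel frame, a Jacobi field with $J'(0)=0$ thus satisfies $|J(t)-J(0)|\le\frac14\max_{[0,r]}|J|$ on $[0,r]$. So it has no zero there unless $J\equiv0$.

Consequently $J'=SJ$ defines a symmetric operator $S$ on $[0,r]$, with $S(0)=0$ and $S'=-S^2-\mathcal R\le0$. Thus $S\le0$, and $(|J|^2)'=2\langle SJ,J\rangle\le0$. Equality forces $SJ=0$. ∎

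## 3. Lifting families of curves

Horizontal lifts are not unique at singular leaves. We show that almost horizontal lifts can nevertheless be chosen continuously in any compact family.

Let $K$ be a compact metric space, and let $f,g:K\to M$ be continuous. Write $f\sim g$ if there is a *vertical homotopy* between them. This means a homotopy $\Gamma(\omega,u)$ such that $\partial_u\Gamma$ exists, is jointly continuous and is vertical. Vertical homotopies can be reversed and, after reparametrization, concatenated.

**Lemma 4.** *Let $C\subset M$ be compact and $0<\eta\le1$. There is $\delta_0>0$, depending only on $C$ and $\eta$, such that the following holds for $0<\delta\le\delta_0$.*

*Suppose $f\sim g$ by a homotopy $\Gamma$ with image in $C$, and $g':K\to M$ is continuous with $d(g,g')\le\delta$. Then there is a continuous vector field $X$ along $f$ such that, pointwise on $K$,*
$$|X|\le d(g,g')+\eta\delta,\qquad |AX|\le\eta\delta.$$
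*Moreover $\exp_fX\sim g'$, by a homotopy that stays within distance $2\delta$ of the image of $\Gamma$.*

*Proof.* Take $3\delta_0$ smaller than the injectivity radius on $C$. Put $\psi(x,y)=\frac12d(x,y)^2$.

*Step 1: drag $g'$ along its leaves.* Let $x(u)=\Gamma(\omega,u)$ run from $g(\omega)$ to $f(\omega)$. For a constant $\mu>0$, solve
$$\dot y=-\mu A\nabla_y\psi(x(u),y),\qquad y(0)=g'(\omega).$$
Along a solution,
$$\frac{d}{du}\psi(x,y)=\langle\nabla_x\psi,\dot x\rangle-\mu\langle A\nabla_y\psi,\nabla_y\psi\rangle. \tag{1}$$
Both inner products are continuous functions on the compact set
$$\{(\omega,u,y):d(\Gamma(\omega,u),y)\le3\delta\}.$$

The second inner product is nonnegative. Where it vanishes, the short geodesic from $x$ to $y$ is horizontal at $y$, hence also at $x$. Since $\dot x$ is vertical, the first inner product vanishes there too. By compactness, for large $\mu$ the right side of (1) is at most $\eta^2\delta^2/2$ on the whole set.

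It follows that $d(x,y)^2\le d(g,g')^2+\eta^2\delta^2\le2\delta^2$. So the solutions exist on $[0,1]$, and they depend continuously on $\omega$. They form a vertical homotopy from $g'$ to a map $\exp_fX_0$, where
$$|X_0|\le d(g,g')+\eta\delta\le2\delta.$$

*Step 2: make the displacement almost horizontal.* Now keep $x=f(\omega)$ fixed. Starting at $\exp_xX_0$, follow $\dot y=-A\nabla_y\psi(x,y)$ for time $T=4/\eta$. This is again a vertical homotopy, and $d(x,y)$ does not increase.

Write $y=\exp_xX$. The equation becomes $\dot X=-A_xX+O(|X|^2)$, with a constant depending only on $C$. Hence
$$X(T)=e^{-TA_x}X_0+O(T\delta^2).$$
Since $\|A_xe^{-TA_x}\|\le1/T$, we get $|A_xX(T)|\le\eta\delta/2+O(T\delta^2)$. This is at most $\eta\delta$ if $\delta_0$ is small. Take $X=X(T)$. ∎

The constant $\mu$ depends on $\Gamma$, but $\delta_0$ does not. This allows us to iterate.

**Proposition 5.** *Let $\sigma:K\times[0,1]\to M$ be continuous, with the curves $\sigma_\omega=\sigma(\omega,\cdot)$ uniformly Lipschitz. Let $f\sim\sigma(\cdot,0)$ and $\eta>0$. Then there is a family of broken geodesics $c:K\times[0,1]\to M$ with*
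$$c(\cdot,0)=f,\qquad c(\cdot,1)\sim\sigma(\cdot,1),\qquad |\dot c_\omega|\le\operatorname{Lip}\sigma_\omega+\eta,\qquad |A\dot c_\omega|\le\eta.$$
*The break times are independent of $\omega$, and the initial velocity of each piece depends continuously on $\omega$.*

*Proof.* Assume $\eta\le1$, and let $\ell\ge1$ bound all the Lipschitz constants. Let $C$ be the closed $2\ell$-neighbourhood of the image of the given vertical homotopy. We use Lemma 4 for $C$ and $\eta/(2\ell)$, with $\delta=\ell/j$ for a large integer $j$.

Put $f_0=f$. Given $f_i\sim\sigma(\cdot,i/j)$, apply the lemma with $g'=\sigma(\cdot,(i+1)/j)$. This gives $X_i$, and we put $f_{i+1}=\exp_{f_i}X_i$. Each new homotopy lies within $2\ell/j$ of the previous one, so all $j$ steps stay in $C$.

On $[i/j,(i+1)/j]$, let $c$ be the geodesic with initial velocity $jX_i$. Then
$$|jX_i|\le\operatorname{Lip}\sigma_\omega+\eta/2,\qquad |A(jX_i)|\le\eta/2.$$
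Along each piece, $|A\dot c|$ changes by $O(\ell^2/j)$. For large $j$ this is at most $\eta/2$. ∎

Taking $K$ to be a point recovers the standard fact that the distance to a union of leaves is constant on every leaf.

## 4. A convex exhaustion by unions of leaves

The following is the Cheeger–Gromoll construction [CG], carried out in the leaf space.

**Lemma 6.** *There is a convex $1$-Lipschitz function $\beta:M\to\mathbb R$, constant on leaves, such that each sublevel set of $\beta$ lies in some $B_R(L_0)$.*

*Proof.* Put $\rho=d(\cdot,L_0)$. If $\rho$ is bounded, take $\beta=0$.

Otherwise let $d_R$ be the distance to $\{\rho\ge R\}$. The functions $R-d_R$ are $1$-Lipschitz, constant on leaves, and zero on $L_0$. Let $\beta$ be a locally uniform limit along a sequence $R\to\infty$.

By Toponogov's theorem, $(d_R^2)''\le2$ in the barrier sense along unit speed geodesics. The functions $(R^2-d_R^2)/(2R)$ therefore have second derivative at least $-1/R$. They also converge to $\beta$, so $\beta$ is convex.

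Suppose that $\beta(x_i)\le b$ and $\rho(x_i)\to\infty$. Fix $o\in L_0$. After moving $x_i$ within its leaf, we may assume $d(o,x_i)\le\rho(x_i)+1/i$. Shortest segments from $o$ to $x_i$ subconverge to a ray $\gamma$ with $\rho(\gamma(s))=s$.

By convexity, $\beta\le\max(b,0)$ on $\gamma$. But $d_R(\gamma(s))\le R-s$ for $R\ge s$, so $\beta(\gamma(s))\ge s$ for all $s$. This is a contradiction. ∎

Since $\beta$ is Lipschitz and constant on leaves, its derivative in a vertical direction is zero. Convexity then gives
$$\beta(\exp_xw)\ge\beta(x)\qquad\text{for every vertical }w\in T_xM. \tag{2}$$

## 5. Permanently vertical vectors generate vertical geodesics

**Proposition 7.** *Let $\Omega=\{\beta<b\}$, and let $v$ be a unit vector at $p\in\Omega$. Suppose every vector in $\mathcal O_\Omega(v)$ is vertical and $r$-good. Then $\gamma_v|_{[0,r]}$ is vertical.*

The idea is to let the geodesic grow in $n$ stages. During each stage, its foot point follows a horizontal lift of the path its tip traced in the previous stage. The motion of the foot is orthogonal to the growth, so the *squared* speed rises by at most $r^2/n^2$ per stage. At the end, the tip is within $r/\sqrt n$ of the leaf of the foot. A degree argument lets us prescribe the final vector.

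*Proof.* Let $n$ be so large that $\varepsilon=r/\sqrt n$ satisfies $\beta(p)+3\varepsilon<b$. Let $D$ be the set of all unit vectors with foot point in the closed ball of radius $3n\varepsilon+1$ about $p$. Put $K=D\times[0,r]$.

**Step 1: the iteration.** Fix $\eta>0$. For $\omega=(w,t)\in K$ we construct a broken geodesic $c_\omega:[0,n]\to M$ starting at $\operatorname{pr}(w)$. On the part already constructed, let $V_\omega$ be the parallel field with $V_\omega(0)=w$, and put
$$\sigma_\omega(s)=\exp\Big(\frac{st}{n}V_\omega(s)\Big).$$

Let $c_\omega$ be constant on $[0,1]$. Then $c(\cdot,1)=\sigma(\cdot,0)$.

Suppose $c$ is defined on $[0,k]$, where $k<n$, and $c(\cdot,k)\sim\sigma(\cdot,k-1)$. Apply Proposition 5 to $\sigma|_{[k-1,k]}$ and $f=c(\cdot,k)$. This defines $c$ on $[k,k+1]$, with $c(\cdot,k+1)\sim\sigma(\cdot,k)$.

The resulting family satisfies
$$c_\omega(k+1)\in L_{\sigma_\omega(k)}\qquad(0\le k<n), \tag{3}$$
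$$|A\dot c_\omega|\le\eta,\qquad \sup_{[k,k+1]}|\dot c_\omega|\le\sup_{[k-1,k]}|\dot\sigma_\omega|+\eta\qquad(1\le k<n). \tag{4}$$
The following maps are continuous on $K$:
$$W(\omega)=V_\omega(n),\qquad \lambda(\omega)=\sup|\dot c_\omega|,\qquad y(\omega)=\sigma_\omega(n-1).$$

**Step 2: an a priori estimate.** *If $\eta$ is small enough, then every $\omega$ with $W(\omega)=v$ and $\lambda(\omega)\le3\varepsilon$ satisfies $\lambda(\omega)\le2\varepsilon$ and $\sup|\dot\sigma_\omega|\le2\varepsilon$.*

Suppose not. Take $\eta_j\to0$ and counterexamples $c_j,V_j,\sigma_j$, with $n$ fixed. The curves $V_j$ are $3\varepsilon$-Lipschitz in $TM$ and end at $v$. After passing to a subsequence, the parameters $t_j$ converge, and $c_j,V_j,\sigma_j$ converge uniformly to $c,V,\sigma$.

In local coordinates the derivatives of $c_j$ and $V_j$ converge weakly. Hence $A\dot c=0$ and $\nabla_sV=0$ almost everywhere. So $V$ is parallel along the Lipschitz horizontal curve $c$. By (3),
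$$\beta(c(k+1))=\beta(\sigma(k)).$$

We claim that $V([0,n])\subset\mathcal O_\Omega(v)$, and argue backwards from $V(n)=v$. Suppose that $V(k+1)\in\mathcal O_\Omega(v)$ and $\beta(c(k+1))\le\beta(p)$. Since $c$ is $3\varepsilon$-Lipschitz, $c([k,k+1])\subset\Omega$. Lemma 1 gives $V([k,k+1])\subset\mathcal O_\Omega(v)$. In particular $V(k)$ is vertical, and (2) yields
$$\beta(c(k))\le\beta(\sigma(k))=\beta(c(k+1))\le\beta(p).$$
This proves the claim. Thus every $V(s)$ is vertical and $r$-good.

Put $\tau=st_j/n$. Let $J$ be the Jacobi field along $\gamma=\gamma_{V_j(s)}$ with $J(0)=\dot c_j(s)$ and $J'(0)=0$. Then $\dot\sigma_j(s)=J(\tau)+\frac{t_j}{n}\dot\gamma(\tau)$. Since $\langle J,\dot\gamma\rangle$ is constant,
$$|\dot\sigma_j|^2=|J(\tau)|^2+\frac{2t_j}{n}\langle\dot c_j,V_j\rangle+\frac{t_j^2}{n^2}.$$

By continuous dependence of Jacobi fields and $r$-goodness of $V$, we have $|J(\tau)|\le(1+o(1))|\dot c_j|$ uniformly in $s$. Also $\langle\dot c_j,V_j\rangle\to0$ uniformly. Indeed, any limit of vectors $\dot c_j(s_j)$ lies in $\ker A$ by (4), while $V$ is vertical. Therefore
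$$|\dot\sigma_j|^2\le|\dot c_j|^2+\frac{r^2}{n^2}+o(1).$$

Since $\dot c_j=0$ on $[0,1]$, this inequality and (4) give, by induction on $k\le n$,
$$\sup_{[k-1,k]}|\dot c_j|^2\le\frac{(k-1)r^2}{n^2}+o(1),\qquad \sup_{[k-1,k]}|\dot\sigma_j|^2\le\frac{kr^2}{n^2}+o(1).$$
Both are at most $\varepsilon^2+o(1)$. This contradiction proves the estimate.

Fix $\eta$ so small that the estimate holds and $n\eta<2\varepsilon$.

**Step 3: degree.** We use the local mod 2 degree, with its excision property and homotopy invariance; see [D, VIII.4]. In the form we need, let $G$ be relatively open in $SM\times[t_1,t_2]$, where $SM$ is the unit tangent bundle. If $W:G\to SM$ is continuous and $W^{-1}(v)$ is compact, then the degree over $v$ of $W(\cdot,t)$ on the slice $G_t$ is independent of $t$.

Put
$$G=\{\omega\in\operatorname{int}D\times[0,r]:\lambda(\omega)<3\varepsilon\},\qquad Z=\{\omega\in K:W(\omega)=v,\ \lambda(\omega)\le2\varepsilon\}.$$
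The set $Z$ is compact. For $(w,t)\in Z$, the foot point of $w$ is within $2n\varepsilon$ of $p$, so $Z\subset G$. By Step 2, $Z=G\cap W^{-1}(v)$.

For $t=0$ we have $\sigma_\omega=c_\omega$, so (4) gives $\lambda\le n\eta<2\varepsilon$. Hence $G_0=\operatorname{int}D$. The maps $w\mapsto V_{(w,0)}(s)$, for $0\le s\le n$, form a homotopy from the inclusion to $W(\cdot,0)$. This homotopy moves foot points by at most $2n\varepsilon$, so it avoids $v$ on $\partial D$.

Therefore $W(\cdot,t)|_{G_t}$ has degree $1$ over $v$ for $t=0$, and hence for every $t\in[0,r]$.

For $\omega=(w,t)\in Z$ we have $c_\omega(n)=p$ and $\sigma_\omega(n)=\gamma_v(t)$. By (3) and Step 2,
$$y(\omega)\in L_p,\qquad d\big(y(\omega),\gamma_v(t)\big)\le2\varepsilon. \tag{5}$$

**Step 4: conclusion.** Letting $n\to\infty$ in (5) shows that $\gamma_v([0,r])$ lies in the closure of $L_p$. Since $L_p$ need not be closed, we use the degree once more.

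Fix $t_0\in[0,r]$, and take $Q,U,\varrho$ as in (E) at $\gamma_v(t_0)$. It suffices to show that $\varrho\circ\gamma_v$ is constant near $t_0$, for then $\gamma_v$ lies in $Q$ near $t_0$.

Suppose instead that $\gamma_v([t_1,t_2])\subset U$ and $\varrho(\gamma_v(t_1))\ne\varrho(\gamma_v(t_2))$, where $0\le t_1<t_2\le r$. Choose $\alpha$ strictly between these two values and outside the countable set $\varrho(L_p\cap U)$. Carry out Steps 1–3 with $n$ so large that the closed $2\varepsilon$-neighbourhood of $\gamma_v([t_1,t_2])$ lies in $U$ and
$$2\varepsilon<|\varrho(\gamma_v(t_i))-\alpha|\qquad(i=1,2).$$
Put
$$G'=\{\omega=(w,t)\in G:\ t_1\le t\le t_2,\ \varrho(y(\omega))<\alpha\}.$$

By (5), $\varrho\circ y$ omits the value $\alpha$ on the part of $Z$ over $[t_1,t_2]$. Hence $Z\cap G'$ is compact, and the degree of $W(\cdot,t)$ on $G'_t$ is independent of $t$.

Again by (5), at one endpoint of $[t_1,t_2]$ the slice $G'_t$ contains all of $Z_t$, and at the other it contains none of $Z_t$. The two degrees are $1$ and $0$. This contradiction completes the proof. ∎

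## 6. Proof of Theorem D

Let $p$ be the foot point of $v$, and let $N$ be its dual leaf. Fix $T>0$ and $b>\beta(p)$, and put $\Omega=\{\beta<b\}$. By $(*)$ and Lemmas 3 and 6, there is $r>0$ such that every unit vector based in $\Omega\cap\{d(\cdot,N)\le T\}$ is $r$-good.

Let $u$ be a unit vector such that $\mathcal O_\Omega(u)$ consists of vertical vectors based within distance $T$ of $N$. For example, $u=v$.

**Strips of width $r$.** Let $c$ be a horizontal unit speed geodesic segment in $\Omega$. Let $V$ be a parallel field along $c$ with values in $\mathcal O_\Omega(u)$. Put $F(s,t)=\exp(tV(s))$ for $0\le t\le r$, and $J=\partial_sF$. By Proposition 7, the $t$-lines of $F$ are vertical.

The length of the horizontal part $J^H$ is independent of $t$. To see this, take $\varrho$ as in (E) at $F(s_0,t_0)$. Near $(s_0,t_0)$, the function $\varrho(F(s,t))$ is independent of $t$, and
$$|J^H(s_0,t)|=\lim_{s\to s_0}\frac{\varrho(F(s,t))}{|s-s_0|}.$$

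On the other hand, $J$ is a Jacobi field along each $t$-line, with $|J(0)|=1$ and $J'(0)=0$. Since $V(s)$ is $r$-good,
$$1=|J^H|\le|J|\le1.$$
So $J$ is horizontal, and it is parallel along the $t$-lines.

We now have $\nabla_t\partial_tF=\nabla_t\partial_sF=\nabla_s\partial_tF=0$. By the Jacobi equation, the tangent planes of $F$ have zero curvature. The operator $R(\cdot,J)J$ is nonnegative, so $R(\partial_tF,J)J=0$. It follows that $\nabla_t\nabla_sJ=0$. Since $\nabla_sJ=0$ at $t=0$, it vanishes everywhere.

Thus $F$ is a totally geodesic flat strip. Its $s$-lines are horizontal geodesics in $\Omega$, and $\partial_tF$ is parallel along them. In particular,
$$\Phi_t(\mathcal O_\Omega(u))\subset\mathcal O_\Omega(\Phi_tu)\qquad(0\le t\le r).$$

**The reverse inclusion.** Let $w\in\mathcal O_\Omega(u)$. We have shown that parallel transport along $\gamma_w|_{[0,t]}$ maps $H_{\gamma_w(0)}$ into $H_{\gamma_w(t)}$. It is onto, because the two points lie in the same leaf.

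Let $\tilde c$ be a horizontal unit speed geodesic segment in $\Omega$ starting at $\gamma_w(t)$. Its initial velocity is the parallel translate of the initial velocity of a horizontal geodesic $c$ starting at $\gamma_w(0)$. Form the strip $F$ over $c$ with $V(0)=w$.

As long as $c$ stays in $\Omega$, we have $F(s,t)=\tilde c(s)$, and hence $\beta(c(s))=\beta(\tilde c(s))$. So $c$ cannot reach $\{\beta=b\}$ on the parameter interval of $\tilde c$. Parallel transport along $\tilde c$ therefore preserves $\Phi_t(\mathcal O_\Omega(u))$. This proves
$$\Phi_t(\mathcal O_\Omega(u))=\mathcal O_\Omega(\Phi_tu)\qquad(0\le t\le r).$$
All these vectors are vertical.

**Iteration.** Apply the above successively to $u=\Phi_{kr}v$ for $0\le kr\le T$. This is permitted because, inductively, $\mathcal O_\Omega(\Phi_{kr}v)=\Phi_{kr}(\mathcal O_\Omega(v))$ consists of vertical vectors based within distance $kr$ of $N$.

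We obtain both assertions of the theorem inside $\Omega$, for $0\le t\le T$. Now let $b,T\to\infty$, and apply the same argument to $-v$. ∎

## 7. Proofs of the main results

### Proof of Theorem A

We work in either setting, (S) or (R).

**A geodesic normal to one dual leaf is normal to every dual leaf it meets.** Let $v$ be a unit normal vector of a dual leaf $N$. Put $w=\Phi_tv$, and let $N'$ be the dual leaf through its foot point. By Lemma 2 and Theorem D(b),
$$\Phi_{-t}(\mathcal O(w))=\mathcal O(v)\subset\nu N.$$

The set $\mathcal O(w)$ is a dual leaf in $TM$, and $\operatorname{pr}:\mathcal O(w)\to N'$ is surjective. It is a submersion at some point $w'$. In case (S) this follows from Sard's theorem. In case (R) it holds at every point, because the generating fields of $N'$ and their flows lift to those of $\mathcal O(w)$.

Let $\xi$ be tangent to $N'$ at $\operatorname{pr}(w')$. Choose a $C^1$ curve $w(a)$ in $\mathcal O(w)$ with $w(0)=w'$ whose foot point has initial velocity $\xi$. The unit speed geodesics with initial vectors $\Phi_{-t}w(a)$ start normally on $N$. By the first variation formula, $\langle\xi,w'\rangle=0$.

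So $w'\in\nu N'$, and Lemma 2 gives $w\in\mathcal O(w')\subset\nu N'$, as claimed.

**Completeness.** Suppose a dual leaf $N$ is incomplete. Then there is a piecewise $C^1$ curve $\alpha:[0,1)\to N$ of finite length that has no limit in $N$. It converges in $M$ to a point $x$.

Let $N'$ be the dual leaf of $x$. Let $Q$ be a compact neighbourhood of $x$ in $N'$, and put $h=d(\cdot,Q)$. For $z\notin Q$ close to $x$, a shortest segment from $Q$ to $z$ starts in the interior of $Q$. It is therefore normal to $N'$, and hence normal to the dual leaf of $z$.

By the first variation formula, for parameters near $1$ the locally Lipschitz function $h\circ\alpha$ has derivative zero wherever it is positive and differentiable. So it is constant near $1$. The constant is $0$, because $\alpha\to x$.

Thus $\alpha$ eventually lies in $Q$, which gives $N=N'$. Since $Q$ is compact in $N$, the curve $\alpha$ converges to $x$ in $N$. This is a contradiction, so all dual leaves are complete.

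In case (S), the tangent spaces of the dual leaves are spanned by smooth vector fields [W, Proposition 2.1]. Together with the two properties just proved, this shows that the dual leaves form a singular Riemannian foliation. ∎

### Proof of Corollary B

Let all sectional curvatures at $x$ be positive, and let $N$ be the dual leaf of $x$. A complete leaf of full dimension would equal $M$, so $H_x\ne0$.

If $\nu_xN\ne0$, then Lemma 2 and Theorem D(a) give a plane of zero curvature at $x$. Hence $N$ is open. It is complete by Theorem A, so $N=M$. ∎

### Proof of Theorem C

By [BG], $P$ is a $C^{1,1}$ Riemannian submersion. In particular it is a transnormal submetry in the sense of [LW]. We use two results of Lytchak and Wilking on transnormal submetries of complete nonnegatively curved manifolds:

- All fibres are $C^2$ [LW, Theorem 1.6].
- If all dual leaves are complete, then all fibres are $C^\infty$ (see [LW, §1.5.5]).

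We first note that if all fibres are $C^k$, with $2\le k\le\infty$, then $P$ is $C^k$. Given $x\in M$, choose points $z_i$ close to $P(x)$ such that the functions $d(z_i,\cdot)$ are smooth coordinates near $P(x)$. We have
$$d(z_i,P(\cdot))=d(P^{-1}(z_i),\cdot).$$
The shortest segment from $P^{-1}(z_i)$ to $x$ is unique and remains shortest beyond $x$. So the normal exponential map of this fibre is a local $C^{k-1}$ diffeomorphism at the corresponding vector. The gradient of the distance to the fibre is then $C^{k-1}$ near $x$. Hence the coordinates of $P$ are $C^k$ near $x$.

By the first result, $P$ is $C^2$, so we are in setting (R). Either hypothesis of Theorem C implies $(*)$. By the proof of Theorem A, the dual leaves are complete. By the second result the fibres are $C^\infty$, and therefore so is $P$. ∎

## References

[BG] V. N. Berestovskii and L. Guijarro, *A metric characterization of Riemannian submersions*, Ann. Global Anal. Geom. 18 (2000), 577–588.

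[CG] J. Cheeger and D. Gromoll, *On the structure of complete manifolds of nonnegative curvature*, Ann. of Math. 96 (1972), 413–443.

[CS] J. Cao and M.-C. Shaw, *The smoothness of Riemannian submersions with nonnegative sectional curvature*, arXiv:math/0309328.

[D] A. Dold, *Lectures on Algebraic Topology*, Springer, 1972.

[G] L. Guijarro, *On the metric structure of open manifolds with nonnegative curvature*, Pacific J. Math. 196 (2000), 429–444.

[LW] A. Lytchak and B. Wilking, *Smoothness of submetries*, arXiv:2411.15324.

[P] G. Perelman, *Proof of the soul conjecture of Cheeger and Gromoll*, J. Differential Geom. 40 (1994), 209–212.

[Sh] V. A. Sharafutdinov, *The radius of injectivity of a complete open manifold of nonnegative curvature*, Dokl. Akad. Nauk SSSR 231 (1976), 46–48.

[SS] R. J. M. e Silva and L. D. Sperança, *On the completeness of dual foliations on nonnegatively curved symmetric spaces*, Rev. Mat. Iberoam. 38 (2022), 851–856.

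[St] P. Stefan, *Accessible sets, orbits, and foliations with singularities*, Proc. London Math. Soc. 29 (1974), 699–713.

[W] B. Wilking, *A duality theorem for Riemannian foliations in nonnegative sectional curvature*, Geom. Funct. Anal. 17 (2007), 1297–1320. Numbering follows arXiv:math/0606190.
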